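\documentclass[11pt,a4paper,leqno,twoside]{amsart}
\usepackage{latexsym,amssymb,amsmath,amsthm}
\usepackage[english]{babel}

\def\OO{\mathbb O}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\GG{\mathbb G}
\def\QQ{\mathbb Q}
\def\bA{\mathbf A}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cI{{\mathcal I}}
\def\cP{{\mathcal P}}
\def\cW{{\mathcal W}}
\def\a{\alpha}
\def\b{\beta}
\def\s{\sigma}
\def\om{\omega}
\def\lam{\lambda}
\def\Yb{\overline Y}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pf}{Pf}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[The Cayley plane and diagonal cubic surfaces]
{The Cayley plane and the arithmetic \linebreak of diagonal cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

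\begin{abstract}
The $27$ lines of a cubic surface index the weights of the minimal
representation of $E_6$, whose closed orbit is the Cayley plane. We show that
five-tuples of points on the surface sweep out an elevenfold in the Cayley plane,
which the octonionic lines cut along Del Pezzo threefolds. We deduce that on a
diagonal cubic surface with a rational point, over any number field, the rational
points are dense in the Brauer--Manin set. This is the weak approximation half of
the conjecture of Colliot-Th\'el\`ene and Sansuc for these surfaces. More
precisely, their universal torsors satisfy the Hasse principle, and those which
have a rational point are retract rational.
\end{abstract}

\maketitle

\section{Introduction}

When a smooth cubic surface $X$ is defined over a number field $k$, the Galois
group permutes its $27$ lines through the Weyl group of $E_6$. Since Manin
\cite{manin}, this action has been expected to govern the rational points. It
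determines the Brauer group of $X$ modulo constants, and the reciprocity law
confines $X(k)$ to a closed subset $X(\bA_k)^{\Br}$ of the adelic space, the
Brauer--Manin set. Colliot-Th\'el\`ene and Sansuc conjectured that $X(k)$ is
dense in this set. The standard test case is that of the {\it diagonal} surfaces
$$a_0x_0^3+a_1x_1^3+a_2x_2^3+a_3x_3^3=0,\qquad a_0a_1a_2a_3\ne 0,$$
studied in depth in \cite{cks}. The obstruction is already non trivial for
$x^3+y^3+z^3=2w^3$ over $\QQ$, although this surface has many rational points
\cite{hb}.

Manivel asked in \cite{mv} what the Lie group $E_6$, and not only its Weyl group,
has to say about the lines. He read their classical configurations in the
geometry of the Cayley plane $\OO\PP^2\subset\PP^{26}$. Does the Lie group also
know about the rational points? Our aim is to show that it does, and to prove
the following statement.

\begin{theo}\label{main}
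Let $X$ be a diagonal cubic surface over a number field $k$. If $X$ has a
rational point, then $X(k)$ is dense in $X(\bA_k)^{\Br}$.
\end{theo}

The proof is unconditional. It goes through the universal torsors of $X$, for
which we establish the two properties required by the descent method \cite{cs1}.

\begin{theo}\label{torsors}
Let $X$ be a diagonal cubic surface with a rational point, over a field $k$ of
characteristic zero.
\begin{enumerate}
\item Every universal torsor over $X$ which has a rational point is retract
rational.
\item If $k$ is a number field, the universal torsors over $X$ satisfy the Hasse
principle and weak approximation.
\end{enumerate}
\end{theo}

Our main idea is to work with five points at a time. For each line $\ell$ of an
arbitrary smooth cubic surface, the divisor $-K_X+\ell$ has five independent
sections. Evaluating them at five points gives a determinant. These $27$
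determinants parametrize a variety $Z\subset\PP^{26}$, whose geometry mirrors the
configuration of the lines:
\smallskip

\begin{center}
\begin{tabular}{ccc}
{\it On the surface} & \qquad & {\it On the variety $Z$} \\
Line & & Singular point \\
Pencil of conics & & Pencil of quadrics containing $Z$ \\
Six skew lines & & Rational map onto the space of conics \\
Point outside the lines & & Cayley plane containing $Z$
\end{tabular}
\end{center}

\begin{theo}\label{geom}
The variety $Z$ has dimension eleven. It is smooth outside the $27$ coordinate
points, where it is a cone over the spinor tenfold. Each point of $X$ outside the
lines defines a Cayley plane containing $Z$. A general $\OO$-line of this plane
cuts $Z$ along a smooth Del Pezzo threefold of degree at least five.
\end{theo}

The $\OO$-lines form a homogeneous space of $E_6$, and Del Pezzo varieties of
degree at least five have a very simple arithmetic. This gives a hold on all the
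twisted forms of $Z$. We come back from $Z$ to $X$ through curves of genus two,
at the price of a multiplication by two. On a diagonal surface the symmetries of
order three allow us to remove this factor.

We should say what we do not prove. The Hasse principle for $X$ itself is out of
reach of our method, since a rational point is needed to produce the Cayley
plane. For a cubic surface which is not diagonal, we only obtain the weaker
Proposition \ref{general}.

\medskip
Three earlier lines of work are close to ours.

\smallskip\noindent {\bf Descent.} Universal torsors were introduced by
Colliot-Th\'el\`ene and Sansuc \cite{cs1}. Salberger and Skorobogatov proved the
analogue of Theorem \ref{main} for Del Pezzo surfaces of degree four, hence for
cubic surfaces with a rational line \cite{sas}. Their proof relies on a pencil of
conics, which a minimal cubic surface does not have. Swinnerton-Dyer proved the
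Hasse principle for large families of diagonal surfaces, assuming the finiteness
of Tate--Shafarevich groups \cite{sd2}.

\smallskip\noindent {\bf Chords, tangents and cycles.} Using the composition law
of \cite{manin}, Swinnerton-Dyer reduced weak approximation on a cubic surface
with a rational point to a question at finitely many places, which he could
settle on examples \cite{sd1}. Moving zero-cycles along curves with assigned
nodes is the method of Coray and Colliot-Th\'el\`ene \cite{ct}. The rank two
bundle attached to five points is the one which gives the Pfaffian equations of
$X$ \cite{bea}, and Voisin has used such bundles to study zero-cycles \cite{voi}.

\smallskip\noindent {\bf Homogeneous spaces.} Derenthal, and Serganova and
Skorobogatov, embedded the universal torsor in the cone over the Cayley plane
\cite{der,ss1}. The latter authors also described it as an intersection of
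diagonal translates of that cone \cite{ss2}. Our Proposition \ref{cayley} is
modeled on this description. The advantage of $Z$ over the torsor is that it is
large enough to meet the $\OO$-lines in Fano varieties.

\section{Five points on a cubic surface}

All fields have characteristic zero. In this section and the next one, $X$ is any
smooth cubic surface and the ground field is algebraically closed.

\subsection*{The determinants}
Let $H=-K_X$. Let $S$ be the torus with character group $\Pic X$, and let
$T=S/\GG_m$ be the quotient with character group $H^\perp$, the root lattice of
$E_6$. The universal torsor $Y\to X$ is an $S$-torsor, with ring of functions
$\bigoplus_D H^0(X,D)$.

For a line $\ell$, choose a basis $s_1,\ldots,s_5$ of $H^0(X,H+\ell)$ and put
$$z_\ell(\eta_1,\ldots,\eta_5)=\det(s_a(\eta_b)),\qquad \eta_b\in Y.$$
This defines a map from $Y^5$ to the $27$-dimensional space
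$$J=\bigoplus_\ell\Lambda^5H^0(X,H+\ell)^*.$$
We call $Z$ the closure of its image in $\PP J$. Let $S$ act on $J$ with the
weights $\ell$, so that $T$ acts on $\PP J$. Multiplying one of the $\eta_b$ by
$t\in S$ multiplies the image in $\PP J$ by $t$.

\subsection*{Jumping lines}
Let $B\subset\Hilb^5X$ be the set of subschemes which are not contained in a
plane. Its complement has codimension two. For $w\in B$ we have
$h^1(\cI_w(H))=1$, so by Serre duality there is a unique non split extension
$$0\to\cO(-H)\to\cE_w\to\cI_w(H)\to 0.$$
The $\cE_w$ form a flat family of torsion free sheaves with $c_1=0$, $c_2=2$, and
no cohomology.

Contract six skew lines $E_1,\ldots,E_6$ to points of $\PP^2$, represented by
vectors $p_1,\ldots,p_6$. The other lines come from the lines $L_{ij}$ joining two
of these points, and from the conics $G_i$ through all of them but $p_i$. We
denote the corresponding coordinates on $J$ by $z_i$, $z_{ij}$ and $z'_i$.

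\begin{lemm}\label{conic}
After rescaling the $z_{ij}$ by constants, we have
$$z_iz_jz_{ij}=C(p_i\wedge p_j),$$
where $C$ is a quadratic form on the dual plane depending on the five points.
For five general points $w$, the conic $C$ is general, and the data of this conic
and of the bundle $\cE_w$ are equivalent.
\end{lemm}

\proof Let $\cF$ be a line bundle on a curve of $X$, with
$\chi(\cE_w\otimes\cF)=0$. The determinant of cohomology provides a section
$\theta_\cF$ of a line bundle on $B$. It vanishes exactly where $\cE_w\otimes\cF$
has cohomology, and it is multiplicative in exact sequences \cite{km}.

Take first $\cF=\cO_\ell(-1)=\cO(\ell)/\cO$. Since $\cE_w$ and $\cO(\ell-H)$ have
no cohomology, $R\Gamma(\cE_w\otimes\cF)=R\Gamma(\cI_w(H+\ell))$. So
$\theta_\cF=z_\ell$.

Next let $P$ be the pull-back of the class of a line of $\PP^2$. For a linear form
$\lam$, take for $\cF$ the cokernel of $\lam:\cO(-2P)\to\cO(-P)$. Since
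$\chi(\cE_w(-2P))=\chi(\cE_w(-P))=-2$, the section $\theta_\cF$ is a quadratic form
$C(\lam)$. For $\lam=p_i\wedge p_j$, the sheaf $\cF$ is an extension of
$\cO_{L_{ij}}(-1)$ by $\cO_{E_i}(-1)\oplus\cO_{E_j}(-1)$. Hence $C(p_i\wedge p_j)$
and $z_iz_jz_{ij}$ have the same divisor. The fifteen products $z_iz_jz_{ij}$ are
sections of one line bundle, and the units of $B$ are constant. The formula
follows.

For $w$ general, no four of the points are coplanar, so $\cE_w$ is locally free.
It is trivial on each line, because $z_\ell\ne0$, and therefore comes from
$\PP^2$. There it is a stable bundle with $c_1=0$ and $c_2=2$, and $C$ is its conic
of jumping lines. This conic determines the bundle \cite{bar}. The subschemes
giving a fixed bundle $\cE$ are zero loci of sections of $\cE(H)$, and
$h^0(\cE(H))=6$. So the general fibers of $w\mapsto[C]\in\PP^5$ have dimension at
most five, and this map is dominant. \qed

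\subsection*{Pencils of quadrics}
Let $c$ be one of the $27$ classes of conics, and $\lam_c:X\to\PP^1$ the
associated fibration. Its five singular fibers $\ell_i+\ell'_i$, above points
$e_1,\ldots,e_5$, give five monomials $m_i=z_{\ell_i}z_{\ell'_i}$. For a suitable
contraction, $c$ is the class of the lines through $p_1$. Lemma \ref{conic} then
shows that on $Z$, up to constant factors, the $m_i$ are the values $g(e_i)$ of a
general binary quadratic form $g$.

So any three of the $m_i$ are independent on $Z$, and their relations form the
pencil given by Lagrange's formula:
$$q_{c,\lam}=\sum_{i=1}^5\frac{(\lam-e_i)\,g(e_i)}{\prod_{j\ne i}(e_i-e_j)}=0,
\qquad\lam\in\PP^1.$$
This parametrization of the pencil is intrinsic. Indeed it is projective, and
$q_{c,e_i}$ is the relation in which $m_i$ does not appear.

\begin{prop}\label{quot}
The variety $Z$ has dimension eleven, and $T$ acts on it generically freely. Two
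general five-tuples of points give the same $T$-orbit if and only if they give
the same bundle.
\end{prop}

\proof The $z_i$ and the form $C$ determine the $z_{ij}$. They also determine the
$z'_i$, through the relations of the classes $H-L_{jk}$. The torus $S$ acts simply
transitively on the choices of non zero $z_i$ and of a scale for $C$. Conversely,
the fifteen values $C(p_i\wedge p_j)$ determine $C$. \qed

\section{The Cayley planes}

We recall a few facts from \cite{lm,im}. The Cayley plane $\EE$ has dimension $16$
and canonical bundle $\cO(-12)$. Its $\OO$-lines are eight-dimensional quadrics,
cut out on $\EE$ by linear spaces, and they are parametrized by the dual Cayley
plane $\EE^\vee$. Call two points of $\EE$ {\it collinear} if they lie on an
ordinary line contained in $\EE$. Two non collinear points lie on a unique
$\OO$-line. The $\OO$-lines through a point form an eight-dimensional quadric, and
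those containing an ordinary line form a $\PP^4$.

We use the model attached to a double-six (\cite{mv}, Section 3, Example 3). A
point of the minimal representation is a triple $(x,\om,x')$, made of two vectors
of size six and a skew-symmetric matrix. If $\om^\sharp$ denotes the gradient of
the Pfaffian, the equations of $\EE$ are
\begin{equation}\label{eqE}
\om x=0,\qquad \om^\sharp=x\wedge x',\qquad \om x'=0.
\end{equation}

\subsection*{One Cayley plane for each point}

\begin{prop}\label{cayley}
Let $p\in X$ be outside the lines. The $27$ quadrics $q_{c,\lam_c(p)}$ define a
Cayley plane $\EE_p\supset Z$.
\end{prop}

\proof We see $p$ as a vector, and denote determinants by brackets. Put
$$x_i=z_i,\qquad \om_{ij}=\frac{[ijp]}{\prod_{k\ne i,j}[ijk]}\;z_{ij}.$$
The matrix $\om$ is skew-symmetric. The six equations $\om x=0$ hold on $Z$, since
they are the relations $q_{c,\lam_c(p)}$ for $c=P-E_i$. They imply that
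$x\wedge\om^\sharp=0$, that is,
\begin{equation}\label{tri}
z_i\om^\sharp_{jk}+z_j\om^\sharp_{ki}+z_k\om^\sharp_{ij}=0.
\end{equation}
Let $l,m,n$ be the three other indices. Then $\om^\sharp_{jk}$ is a combination of
$z_{il}z_{mn}$, $z_{im}z_{ln}$ and $z_{in}z_{lm}$. These are three of the monomials
of the class $H-L_{jk}$. The other two are $z_jz'_k$ and $z_kz'_j$.

Apply Lemma \ref{conic} to the contraction of $E_i,E_j,E_k,L_{lm},L_{mn},L_{ln}$,
and let $C'$ be the resulting general quadratic form. The images of $E_i,E_j,E_k$
are the vertices of a triangle with sides $G_i,G_j,G_k$, which we take as the
triangle of reference. Each term of \eqref{tri} is a linear function of the
restriction of $C'$ to the pencil of lines through one vertex. Each mixed
coefficient of $C'$ is seen by only one of these pencils, so it cannot occur. Each
square coefficient, for instance $C'(G_k)$ which is proportional to $z_iz_jz'_k$,
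occurs in two terms with opposite signs. As this holds for every triple, there are
scalars $a_k(p)$ such that on $Z$,
$$\om^\sharp=x\wedge x',\qquad\text{where}\quad x'_k=a_k(p)z'_k.$$

The $(jk)$ component of this equation belongs to the pencil of $c=H-L_{jk}$. Its
first three coefficients are constant multiples of $[ilp][mnp]$, $[imp][lnp]$ and
$[inp][lmp]$. These are the equations of the three corresponding fibers of
$\lam_c$. An automorphism of $\PP^1$ with three fixed points is trivial, so our
relation is $q_{c,\lam_c(p)}$. In particular $a_k(p)$ is an equation of the conic
$G_k$, and is not zero.

At a general point of $Z$ we have $x\wedge x'\ne0$. Then $\om$ has rank four, and
its kernel is spanned by $x$ and $x'$. So $\om x'=0$. The coefficients of these
last six relations are the $[ijp]a_j(p)$ up to constants, so they are the
$q_{c,\lam_c(p)}$ for $c=H-E_i$. We have obtained the equations \eqref{eqE}. \qed

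\subsection*{Local structure}

\begin{prop}\label{local}
The variety $Z$ is defined by the quadrics $q_{c,\lam}$, and each chart
$Z_\ell=\{z_\ell\ne0\}$ is the affine cone over the spinor tenfold. The canonical
bundle of the smooth locus of $Z$ is $\cO(-6)$. The secant variety of $Z$ has
dimension at least $22$.
\end{prop}

\proof Take $\ell=E_6$. The chart $z_6=1$ of $\EE_p$ is an affine space, with
coordinates the $z_{\ell'}$ for the sixteen lines $\ell'$ skew to $\ell$. These are
$z_i$ and $z_{ij}$ for $i,j\le5$, and $z'_6$.

The relations found in the previous proof are polynomial in $p$, and we may
specialize them at $p=p_6$. Then $\om$ becomes a $5\times5$ matrix $\om_0$, and
only $a_6$ survives among the $a_k$. We get the ten equations
$$\om_0x=0,\qquad \Pf_i(\om_0)=\pm a_6(p_6)\,x_iz'_6\quad(1\le i\le5),$$
which define the cone over the spinor tenfold. This cone is integral of dimension
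eleven and contains $Z_\ell$, so they are equal.

The cone is factorial. Its canonical sheaf has a generator $\Omega_\ell$, which is
invariant under $Spin_{10}$ and homogeneous of degree eight. Let $\varpi_\ell$ be
the weight of $E_6$ attached to $\ell$. The sum of the sixteen $\varpi_{\ell'}$ is
$4\varpi_\ell$, so the mean weight of the coordinates $z_{\ell'}/z_\ell$ is
$-\frac34\varpi_\ell$. Thus $\Omega_\ell$ has weight $-6\varpi_\ell$. The units of
$Z_\ell\cap Z_{\ell'}$ are the powers of $z_{\ell'}/z_\ell$, up to constants.
Comparing weights, we find that $\Omega_\ell$ is a constant multiple of
$(z_{\ell'}/z_\ell)^6\Omega_{\ell'}$. These seventeen charts cover $Z$ outside a
$\PP^9$, hence outside codimension two. So the canonical bundle is $\cO(-6)$.

Finally, consider a point with exactly two non zero coordinates, indexed by two
skew lines. The equations show that it is a smooth point of $Z$. Its affine tangent
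space is the coordinate space indexed by these two lines and by the ten lines skew
to both. For the pairs $(E_1,E_2)$ and $(G_3,G_4)$, these two sets of twelve lines
have only $L_{56}$ in common. The two tangent spaces therefore span a $\PP^{22}$,
and Terracini's lemma gives the last claim. \qed

\subsection*{Sections by $\OO$-lines}
We can now finish the proof of Theorem \ref{geom}. Write $Q_\xi$ for the $\OO$-line
of $\xi\in\EE_p^\vee$, and let
$$V_\xi=Z\cap Q_\xi,\qquad I=\{(z,\xi),\ z\in V_\xi\}.$$
Then $I$ is a bundle of quadrics over $Z$, irreducible of dimension $19$.

\begin{prop}\label{three}
For $\xi$ general, $V_\xi$ is a smooth irreducible threefold, with canonical
bundle $\cO(-2)$ and degree at least five.
\end{prop}

\proof By Kleiman's transversality theorem, the general $V_\xi$ is either empty,
or smooth of pure dimension three. The normal bundle of $Q_\xi$ in $\EE_p$ has
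determinant $\cO(4)$, so in the second case the canonical bundle is $\cO(-2)$. No
component then lies in a $\PP^4$. Indeed it would be a cubic hypersurface, whereas
$V_\xi$ is an intersection of quadrics.

Let the image of $I$ in $\EE^\vee_p$ have dimension $16-j$, so that the general
fiber $V$ has pure dimension $3+j$. In $I\times_{\EE^\vee_p}I$, the non collinear
pairs form an open subset $N$ which embeds in $Z\times Z$ as a dense open set. So
$N$ is irreducible of dimension $22$. If $V$ contains a non collinear pair, then
$$2(3+j)+(16-j)\le22,$$
and $j=0$. If not, $V$ spans a linear space in an eight-dimensional quadric. By the
first paragraph this forces $j=1$ and $V=\PP^4$.

Let us exclude this case. Fix a general $z\in Z$. Since the canonical bundle is
$\cO(-6)$, the lines of $Z$ through $z$ form a family of dimension at most four.
The pairs made of such a line and of an $\OO$-line containing it thus have
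dimension at most $4+4$. If $V$ were a $\PP^4$, they would have dimension at least
$8+3$.

So $j=0$. Each component of $V$ spans at least a $\PP^5$, hence no two components,
equal or not, are orthogonal in the $\PP^9$ spanned by $Q_\xi$. Every product of
two components therefore meets $N$. Since $N$ is irreducible, so is $V$.

The secant variety of $Z$ is swept out by those of the $V_\xi$. By Proposition
\ref{local}, $V_\xi$ spans a space of dimension at least $22-16=6$. As
$h^0(V_\xi,\cO(1))=\deg V_\xi+2$, the degree is at least five. \qed

\section{Twisted forms}

Now $X$ is a smooth cubic surface over a field $k$, with $X(k)\ne\emptyset$. It is
then unirational \cite{kol}. If $x\ne y$ are joined by a line not contained in
$X$, we write $x\circ y$ for the third point of $X$ on this line. A
{\it tangential} of $x$ is the third point of a line tangent at $x$ and not
contained in $X$.

\subsection*{Classes of points}
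Fix a universal torsor $Y$ with a rational point above some $y_0\in X(k)$ outside
the lines. Let $\Yb=Y/\GG_m$, a $T$-torsor. For any extension $F/k$, taking fibers
and corestrictions defines a homomorphism \cite{cs1}
$$\Phi:CH_0(X_F)\to H^1(F,S)\subset H^1(F,T).$$
We call $\Phi(x)$ the {\it class} of $x$. The universal torsors are the twists
$Y^\a$, for $\a\in H^1(k,S)$, and $Y^\a(F)$ maps onto the points of class $\a$. Our
constructions of $Z$ and of $\EE_p$, for $p\in X(k)$, are defined over $k$ and are
$T$-equivariant. So we also have twists $Z^\a\subset\EE_p^\a$.

Let $\Sigma=\Phi(X(k))$, and let $\epsilon=\Phi(H^2)$ be the class of a line section.

\begin{lemm}\label{group}
The set $\Sigma$ is a subgroup containing $\epsilon$. The rational points of any
class $\b\in\Sigma$ are Zariski dense. Moreover $2\epsilon=0$, and $6\Phi(x)=0$ for
every $x\in X(F)$ outside the lines.
\end{lemm}

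\proof The set $\Sigma$ contains $0$. Taking chords or tangents, we see that it is
stable under $(\b,\b')\mapsto\epsilon-\b-\b'$. So it is a subgroup containing
$\epsilon$. A unirational parametrization gives a Zariski dense set of points of
one class, and the birational involutions $x\mapsto x\circ u$ carry it to every
other class. Finally, a line with triple contact at $x$ exists over an extension of
degree at most two, so $6\Phi(x)=2\epsilon$. Take $x=y_0$ to get $2\epsilon=0$. \qed

\subsection*{Rationality}
Recall that a Del Pezzo surface of degree at least five is rational as soon as it
has a rational point. Over a number field it satisfies the Hasse principle and weak
approximation (see \cite{va}).

\begin{prop}\label{rat}
If $Z^\a$ has a general pair of $F$-points, it is rational over $F$.
\end{prop}

\proof Let $z,z_1$ be these points, and fix $p\in X(k)$ outside the lines. The
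$\OO$-lines of $\EE^\a_p$ through $z$ form a smooth quadric. It has a rational
point, the $\OO$-line through $z_1$, so it is rational. Send a general point of
$Z^\a$ to the $\OO$-line joining it to $z$. The generic fiber is birational to a
threefold $V$ as in Proposition \ref{three}, and $z$ is a rational point of $V$. A
general pencil of hyperplanes through $z$ fibers $V$ into Del Pezzo surfaces of
degree at least five with a rational point. Hence $V$ is rational, and so is
$Z^\a$. \qed

\begin{prop}\label{cycle}
Let $k$ be a number field. If $Z^\a$ has a smooth point over every completion of
$k$, its smooth locus has a zero-cycle of degree one.
\end{prop}

\proof We use the following case of the fibration theorem of Harpaz and Wittenberg
(\cite{hw}, Section 8), combined with \cite{lia}. Let $M\to\PP^N$ be a dominant
morphism, with $M$ smooth and projective and with rationally connected geometric
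generic fiber. Suppose that the fibers above the closed points of a dense open set
satisfy the Hasse principle and weak approximation over all finite extensions. Then
the Brauer--Manin obstruction to the existence of a zero-cycle of degree one on $M$
is the only one.

Let $I'$ be the variety of triples $(z,\xi,\Pi)$, where $\Pi$ is a hyperplane of
$\PP J^\a$ and $z\in Z^\a\cap Q_\xi\cap\Pi$. Two general local points of $Z^\a$
define an $\OO$-line, so $I'$ has smooth points everywhere locally. The variety of
$\OO$-lines is projective and homogeneous under a group of type $E_6$, and it has
points everywhere locally. By Harder's theorem \cite{har} it has a rational point,
and is therefore rational. So $(z,\xi,\Pi)\mapsto(\xi,\Pi)$ is a fibration over a
rational variety. Its general fibers are Del Pezzo surfaces of degree at least five,
and the fibration theorem applies to a smooth projective model $M$ of $I'$.

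There remains to see that $\Br M$ comes from $\Br k$. Let $F$ be the function field
of $Z^\a\times Z^\a$. By Proposition \ref{rat}, $Z^\a$ is rational over $F$. The
bundle of quadrics $I\to Z^\a$ has a rational section over $F$, obtained by joining
$z$ to a fixed $F$-point. So $M$ is rational over $F$. Since $k$ is algebraically
closed in $F$, the Galois module $\Pic M_{\bar k}$ is stably a permutation module.
Hence $H^1(k,\Pic M_{\bar k})=0$. As $\Br M_{\bar k}=0$, we are done. \qed

\subsection*{Curves of genus two}
We now need a way back from $Z$ to $X$. Fix a general pair $y_1,y_2$ of rational
points of class zero. Blowing them up we get a Del Pezzo surface $X'$ of degree one.
The system $|-2K_{X'}|$ consists of the quadric sections of $X$ which are singular
at $y_1$ and $y_2$. It maps $X'$ two to one onto a quadratic cone in $\PP^3$. Its
smooth members $\Gamma$ have genus two, and three general points of $X$ lie on
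exactly one of them.

Let $\cP$ be the smooth fivefold of pairs $(\Gamma,d)$, with $\Gamma$ smooth and
$d\in\Pic^1\Gamma$. The pairs $(\Gamma,D)$, with $D$ an effective divisor of degree
three on $\Gamma$, form a variety birational to $\Sym^3X$. The map
$D\mapsto D-K_\Gamma$ makes it a smooth conic bundle over $\cP$.

On this conic bundle we have a $T$-torsor, the norm of $\Yb$ along $D$. It is
trivial on the geometric fibers, because the classes in $H^\perp$ have degree zero
on $\Gamma$. So it descends to a $T$-torsor
$$W\longrightarrow\cP,$$
whose fiber at $(\Gamma,D-K_\Gamma)$ has class $\Phi(D)$. The image of $K_\Gamma$ in
$CH_0(X)$ is $2H^2-2y_1-2y_2$, of class zero. So for a point $x$ of $\Gamma$, the
fiber of $W$ at $(\Gamma,x)$ has class $\Phi(x)$.

\begin{prop}\label{WZ}
There is a $T$-equivariant birational map from $W$ to $Z$, defined over $k$. For
every $\b\in\Sigma$, the smooth variety $W^\b$ is rational.
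\end{prop}

\proof Apply our determinants to $w=D+y_1+y_2$. This gives an equivariant rational
map from the norm torsor to $Z$. Let $D$ be general, let $\cE=\cE_w$, and let $s$ be
the section of $\cE(H)$ vanishing on $w$.

The sections of $\cE(H)$ vanishing at $y_1$ and $y_2$ form a space of dimension at
least $6-4=2$. If $s'$ is one of them, $s\wedge s'$ is a quadric section which
contains $D$ and is singular at $y_1$ and $y_2$. It is thus a multiple of the
equation of $\Gamma$. So these sections form exactly a pencil. All of them have
their zeroes on $\Gamma$, and none vanishes on the whole of $\Gamma$ since $\cE$ has
no sections. Since $\cE$ is simple, their residual zeroes move, and describe the
pencil $|D|$.

By Proposition \ref{quot}, the general fibers of $\Sym^3X\dashrightarrow Z/T$ are
therefore the pencils $|D|$, and $\cP$ is birational to $Z/T$. Along the whole
pencil $|D|$ the bundle is $\cE$, so no $z_\ell$ vanishes. A section of the norm
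torsor over $|D|$ thus gives a morphism from $\PP^1$ to a $T$-orbit, which must be
constant. So our map factors through $W$, and it is birational.

For $\b\in\Sigma$, take for $D$ three general rational points of classes $\b,0,0$.
This shows that $W^\b(k)$ is Zariski dense, and Proposition \ref{rat} applies. \qed

\medskip
For $(\Gamma,d)$ general, the system $|2d|$ consists of a single pair of points. Let
$\psi(\Gamma,d)$ be the third point of $X$ on the line that they span. This defines
a rational map $\psi:\cP\dashrightarrow X$, and
\begin{equation}\label{psi}
\Phi(\psi(\Gamma,D-K_\Gamma))=\epsilon-2\Phi(D).
\end{equation}
We also write $\psi$ for the induced maps $W^\b\dashrightarrow X$.

\begin{lemm}\label{tang}
Let $x\in X(F)$ be a general point of class $\b\in H^1(k,S)$. Let $x'$ be its
tangential along a line $\Delta$, defined over $F$, which does not meet the line
$y_1y_2$. Then $x'=\psi(u)$ for some $u\in W^\b(F)$ at which $\psi$ is regular.
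\end{lemm}

\proof The double cover of the cone is \'etale at $x$. It sends the direction of
$\Delta$ to a tangent line of the cone. This line is not a ruling, because the
rulings correspond to the planes through $y_1y_2$. By Bertini's theorem, a general
plane containing it gives a smooth curve $\Gamma$, tangent to $\Delta$ at $x$. The
point $x$ is not a Weierstrass point of $\Gamma$. So $\psi$ is regular at
$(\Gamma,x)$, with value $x'$. The fiber of $W$ there has class $\b$. \qed

\subsection*{From local to global}

\begin{prop}\label{four}
Let $k$ be a number field. If $Y^\a$ has points over every completion of $k$, then
$4\a\in\Sigma$.
\end{prop}

\proof The smooth variety $W^\a$ has points everywhere locally, above pairs
$(\Gamma,x)$. By Propositions \ref{cycle} and \ref{WZ} and the moving lemma, it has
a zero-cycle of degree one. Consider a closed point of $W^\a$, with residue field
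$K$. The conic above its image in $\cP$ has an effective divisor of degree two. This
gives a zero-cycle on $X_K$ of class $2\a$, hence a zero-cycle on $X$ of class
$2[K:k]\a$. Therefore $2\a\in\Phi(CH_0(X))$.

By a theorem of Colliot-Th\'el\`ene (\cite{ct}, Section 3), the group $CH_0$ of a
smooth cubic surface with a rational point is generated by the rational points and
the closed points of degree three. Apply $\psi$ to the generic point of $\Hilb^3X$,
and specialize to a closed point $D$ of degree three. This is possible since
$\Hilb^3X$ is smooth and $X$ is proper. By \eqref{psi} we get a rational point of
class $\epsilon-2\Phi(D)$. So $2\Phi(CH_0(X))\subset\Sigma$. \qed

\medskip
Here is what this gives for an arbitrary cubic surface.

\begin{prop}\label{general}
Let $X$ be a smooth cubic surface with a rational point over a number field, and
let $(x_v)\in X(\bA_k)^{\Br}$. For each place $v$, let $x'_v$ be a tangential of
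$x_v$, and $x''_v$ a tangential of $x'_v$, along lines defined over $k_v$. Then
$(x''_v)$ lies in the closure of $X(k)$.
\end{prop}

\proof By descent theory, $(x_v)$ lifts to some $Y^\a$ (\cite{cs1}, or \cite{sko},
Section 6.1). We consider finitely many places. The class is locally constant, so by
continuity we may suppose that the points and lines are general. By Lemma
\ref{group}, the class of $x'_v$ is the localization of $\b=\epsilon+4\a$, and
$\b\in\Sigma$ by Proposition \ref{four}. By Lemma \ref{tang}, $x''_v$ is the image
of a point of $W^\b(k_v)$. But $W^\b$ is smooth and rational, so it satisfies weak
approximation. \qed

\section{Diagonal surfaces}

From now on $X$ is diagonal, with a rational point. Let $L$ be the \'etale algebra
of degree $27$ obtained by adjoining to $k$ cube roots of $a_1/a_0$, $a_2/a_0$ and
$a_3/a_0$. Over $L$ our surface is the Fermat surface. It is rational, and its lines
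are defined over $L(\zeta)$, where $\zeta$ is a primitive cube root of unity.

\begin{lemm}\label{odd}
The torus $R_{L/k}T$ is rational. For any extension $F/k$, the group $H^1(F,T)$ is
killed by $27$.
\end{lemm}

\proof A torus split by a quadratic extension is rational, whence the first claim.
Over a field containing a factor of $L$, the group $H^1(\cdot,S)$ vanishes since $X$
is rational. Then $H^1(\cdot,T)$ is killed by $3$, because $S\to T\times\GG_m$ is an
isogeny of degree three. It is also killed by $2$, so it vanishes. The second claim
follows by restriction and corestriction. \qed

\subsection*{Three tangentials}
The following identity is what removes the factor two.

\begin{lemm}\label{word}
Suppose that $\zeta\in k$. A general point $x\in X(F)$ can be written as
$$x=(h_1\circ h_2)\circ h_3,$$
where each $h_i$ is a tangential, along a line defined over $F$, of the image of $x$
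by a fixed automorphism of $X$.
\end{lemm}

\proof Consider the diagonal automorphisms
$$\tau=(1,\zeta,1,\zeta^2),\qquad\tau'=(1,1,\zeta,\zeta^2),\qquad
\s=\tau'\tau=(1,\zeta,\zeta,\zeta).$$
It is enough to write $\s^2x$ in the required form. Note that $\s^2x=x\circ\s x$.

Fixing the ratio $x_0:x_2$ defines a smooth plane section through $x$. On this
curve $\tau$ has order three and no fixed point, so it is a translation. Hence
$x+\tau x$ is linearly equivalent to $2\tau^2x$. This means that
$h_1=x\circ\tau x$ is a tangential of $\tau^2x$. In the same way,
$h_2=\tau x\circ\s x$ is a tangential of $\tau'^2\tau x$.

Put $A_i=a_ix_i^3$. The plane spanned by $x,\tau x,\s x$ cuts $X$ along the cubic
$$A_0r^3+A_1(s+\zeta t)^3+A_2(s+t)^3+A_3(s+\zeta^2t)^3=0,$$
on which our three points are $(1,1,0)$, $(1,0,1)$ and $(1,\zeta,0)$. This curve is
smooth in general, as we see by letting $A_2=0$. Let $h_3$ be the tangential of
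$\tau x$ on it. In its group law, with a flex as origin,
$$h_1\circ h_2=x+2\tau x+\s x,\qquad h_3=-2\tau x.$$
Therefore $(h_1\circ h_2)\circ h_3=-x-\s x=\s^2x$.

We must still check that we have composed distinct points. We have $h_1\ne h_2$ since
$x\ne\s x$. If $h_1\circ h_2=h_3$ held identically, then $x+\s x+4\tau x=0$ would
also hold for $A_2=0$. In that case the curve is a Fermat cubic, on which $x$ is a
general point. Modulo torsion, $\tau x$ is equal to $x$, and $\s x$ to $jx$ for a
complex multiplication $j$ of order three. Since $5+j\ne0$, we get a
contradiction. \qed

\subsection*{Retract rationality}
We prove the first part of Theorem \ref{torsors} in the following form.

\begin{prop}\label{retract}
For $\b\in\Sigma$, there is a smooth rational variety $M$ over $k$, and a morphism
$M\to Y^\b$ with a rational section.
\end{prop}

\proof Since $Y^\b$ is a $\GG_m$-torsor over $\Yb^\b$, it is enough to treat
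$\Yb^\b$. Let $F$ be its function field, $y$ its generic point, and $x\in X(F)$ the
image of $y$. We have to write $y$ as the image of an $F$-point of a smooth rational
variety.

\smallskip
Suppose first that $\zeta\in k$. The pull-back of $Y$ by an automorphism $g$ of $X$
is a universal torsor, up to an automorphism of $S$. So the class of $gx$ is that of
$gx_1$, for any rational point $x_1$ of class $\b$. In particular it belongs to
$\Sigma$. Choose $y_1,y_2$ so that the line joining them misses the three tangent
lines of Lemma \ref{word}. By Lemma \ref{tang} we have $h_i=\psi(u_i)$, with
$u_i\in W^{\b_i}(F)$ and $\b_i\in\Sigma$. The product
$$\cW=W^{\b_1}\times W^{\b_2}\times W^{\b_3}$$
is smooth and rational, by Proposition \ref{WZ}. The map
$f=(\psi\circ\psi)\circ\psi:\cW\dashrightarrow X$, where $\circ$ is the chord
operation, is regular at $u=(u_1,u_2,u_3)$, and $f(u)=x$. The variety $\cW$ is a
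torsor under $T'=T^3$, and $f$ is $T'$-invariant. We put
$$\rho:T'\to T,\qquad\rho(t_1,t_2,t_3)=t_1^{-2}t_2^{-2}t_3^2.$$

If $\zeta\notin k$, we make this construction over $k(\zeta)$ for the point $\s x$.
Its conjugate is $\s^2x$, and $x=\s x\circ\s^2x$. We then replace $\cW$ and $T'$ by
their Weil restrictions, $f$ by its chord composition with its conjugate, and $\rho$
by the inverse of its norm.

\smallskip
In both cases we claim that $f$ lifts, on a $T'$-stable neighborhood of $u$, to a
map $g$ to $\Yb^\b$ such that $g(tu')=\rho(t)g(u')$. On $\cW/T'$, compare the
pull-back of $\Yb^\b$ with the $T$-torsor $\rho_*\cW$. Formula \eqref{psi} computes
the class of $\psi$ at the generic point of $\cP$ after a quadratic extension, which
is harmless by Lemma \ref{odd}. Together with
$\Phi(a\circ b)=\epsilon-\Phi(a)-\Phi(b)$, it shows that our two torsors differ at
the generic point by an element of $H^1(k,T)$. A generically trivial torsor under a
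torus, on a smooth variety, is locally trivial for the Zariski topology \cite{cs2}.
So they differ by this same constant near the image of $u$. There both have an
$F$-point, so the constant vanishes over $F$. It vanishes over $k$, because $\Yb^\b$
is smooth and has a rational point. This proves the claim.

\smallskip
We can thus write $y=t\,g(u)$ with $t\in T(F)$. Let $\iota:T\to T'$ be the inclusion
in the last factor. Then $\rho\iota(t)=t^e$, with $e=2$ or $e=-4$. Choose integers
$m,n$ with $em+27n=1$. Since $t^{27}=N_{L/k}(t)$, we get
$$y=N_{L/k}(t^n)\;g(\iota(t^m)u).$$
So $y$ is the image of an $F$-point of an open subset $M$ of $R_{L/k}T\times\cW$.
This variety is smooth and rational. \qed

\subsection*{Conclusion}
Banecki has shown that on a smooth retract rational variety over an infinite field,
every rational point has a neighborhood which is a retract of an open subset of an
affine space \cite{ban}. The rational points of $Y^\b$ are Zariski dense, so the
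section of Proposition \ref{retract} passes through such a neighborhood. Hence $Y^\b$
is retract rational.

Now let $k$ be a number field, and suppose that $Y^\a$ has points everywhere locally.
By Proposition \ref{four} we have $4\a\in\Sigma$, and by Lemma \ref{odd} we have
$27\a=0$. So $\a=7(4\a)$ belongs to $\Sigma$, and $Y^\a$ has a rational point. This
is the Hasse principle. Finitely many general local points of $Y^\a$ lift to $M$
through the section, and they can be approximated there since $M$ is smooth and
rational. This gives weak approximation, and completes the proof of Theorem
\ref{torsors}.

Finally, $X(\bA_k)^{\Br}$ is the union of the images of the adelic points of the
universal torsors \cite{cs1,sko}. Theorem \ref{main} follows. \qed

\begin{thebibliography}{99}

\bibitem{ban} J. Banecki, {\it Retract rational varieties are uniformly retract
rational}, arXiv preprint (2024).

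\bibitem{bar} W. Barth, {\it Moduli of vector bundles on the projective plane},
Invent. Math. {\bf 42} (1977).

\bibitem{bea} A. Beauville, {\it Determinantal hypersurfaces}, Michigan Math. J.
{\bf 48} (2000).

\bibitem{ct} J.-L. Colliot-Th\'el\`ene, {\it Z\'ero-cycles sur les surfaces de del
Pezzo (Variations sur un th\`eme de Daniel Coray)}, Enseign. Math. {\bf 66} (2020).

\bibitem{cks} J.-L. Colliot-Th\'el\`ene, D. Kanevsky, J.-J. Sansuc,
{\it Arithm\'etique des surfaces cubiques diagonales}, in Lecture Notes in Math.
{\bf 1290}, Springer 1987.

\bibitem{cs1} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, {\it La descente sur les
vari\'et\'es rationnelles II}, Duke Math. J. {\bf 54} (1987).

\bibitem{cs2} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, {\it Principal homogeneous
spaces under flasque tori: applications}, J. Algebra {\bf 106} (1987).

\bibitem{der} U. Derenthal, {\it Universal torsors of Del Pezzo surfaces and
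homogeneous spaces}, Adv. Math. {\bf 213} (2007).

\bibitem{har} G. Harder, {\it Bericht \"uber neuere Resultate der Galoiskohomologie
halbeinfacher Gruppen}, Jber. Deutsch. Math.-Verein. {\bf 70} (1968).

\bibitem{hw} Y. Harpaz, O. Wittenberg, {\it On the fibration method for zero-cycles
and rational points}, Ann. of Math. {\bf 183} (2016).

\bibitem{hb} D.R. Heath-Brown, {\it The density of zeros of forms for which weak
approximation fails}, Math. Comp. {\bf 59} (1992).

\bibitem{im} A. Iliev, L. Manivel, {\it The Chow ring of the Cayley plane},
Compositio Math. {\bf 141} (2005).

\bibitem{km} F. Knudsen, D. Mumford, {\it The projectivity of the moduli space of
stable curves I}, Math. Scand. {\bf 39} (1976).

\bibitem{kol} J. Koll\'ar, {\it Unirationality of cubic hypersurfaces}, J. Inst.
Math. Jussieu {\bf 1} (2002).

\bibitem{lm} J.M. Landsberg, L. Manivel, {\it The projective geometry of
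Freudenthal's magic square}, J. Algebra {\bf 239} (2001).

\bibitem{lia} Y. Liang, {\it Arithmetic of $0$-cycles on varieties defined over
number fields}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013).

\bibitem{manin} Yu.I. Manin, {\it Cubic forms}, second edition, North-Holland 1986.

\bibitem{mv} L. Manivel, {\it Configurations of lines and models of Lie algebras},
J. Algebra {\bf 304} (2006).

\bibitem{sas} P. Salberger, A. Skorobogatov, {\it Weak approximation for surfaces
defined by two quadratic forms}, Duke Math. J. {\bf 63} (1991).

\bibitem{ss1} V. Serganova, A. Skorobogatov, {\it Del Pezzo surfaces and
representation theory}, Algebra Number Theory {\bf 1} (2007).

\bibitem{ss2} V. Serganova, A. Skorobogatov, {\it On the equations for universal
torsors over del Pezzo surfaces}, J. Inst. Math. Jussieu {\bf 9} (2010).

\bibitem{sko} A. Skorobogatov, {\it Torsors and rational points}, Cambridge
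University Press 2001.

\bibitem{sd1} P. Swinnerton-Dyer, {\it Weak approximation and $R$-equivalence on
cubic surfaces}, in Rational points on algebraic varieties, Progr. Math. {\bf 199},
Birkh\"auser 2001.

\bibitem{sd2} P. Swinnerton-Dyer, {\it The solubility of diagonal cubic surfaces},
Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 34} (2001).

\bibitem{va} A. V\'arilly-Alvarado, {\it Arithmetic of del Pezzo surfaces}, in
Birational geometry, rational curves, and arithmetic, Springer 2013.

\bibitem{voi} C. Voisin, {\it Rank $2$ vector bundles and degrees of points of del
Pezzo surfaces}, arXiv preprint (2025).

\end{thebibliography}

\end{document}
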